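\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{Question}{Question}
\newtheorem*{Organization}{Organization}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Rational Varieties without Liftable Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

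\begin{abstract}
Is a smooth projective variety of positive characteristic the image of a smooth proper variety that lifts to characteristic zero? Van Dobben de Bruyn showed that a large fundamental group can prevent this. We show that the answer is negative even for rational varieties: no smooth proper variety that maps onto the blow-up of $\PP^3$ in its $\FF_p$-rational points and lines lifts to characteristic zero. It follows that every smooth projective variety of dimension at least $3$ has a blow-up with the same property. We also obtain simply connected varieties that are not even rationally dominated by liftable ones.

The proof rests on a lifting theorem for divisors. If a divisor on a smooth proper variety is a fiber of a morphism whose image has dimension at least $3$, then a multiple of it extends to any given lift.
\end{abstract}

\maketitle

\section{Introduction}

The first smooth projective variety known not to lift to characteristic zero, due to Serre \cite{serre}, is the quotient of a complete intersection by a finite group. In particular, it is the image of a variety that does lift. For cohomological purposes this is often good enough, since a surjection $Y\to X$ of smooth proper varieties embeds the cohomology of $X$ into that of $Y$. Let us call a surjective morphism $Y\to X$ a \emph{liftable cover} if $Y$ is a smooth proper variety that lifts to characteristic zero.

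Whether every smooth projective variety has a liftable cover was a well-known problem, until van Dobben de Bruyn \cite{vddb} found a counter-example: a sufficiently general divisor in $C^3$, where $C$ is a supersingular curve of genus at least $2$. His proof uses the fundamental group to lift the three morphisms to $C$. It therefore leaves open the following case.

\begin{Question}
\label{question}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. If $X$ is simply connected, or even rational, does it have a liftable cover? Does the existence of a liftable cover depend only on the birational class of $X$?
\end{Question}

There is a lot of freedom in this question. The cover may be inseparable, it may have any dimension, and its lift may be arbitrarily ramified and need not be projective. Moreover, the morphism to $X$ is not required to lift.

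Many varieties as in Question \ref{question} are known not to lift themselves. Liedtke and Satriano \cite{ls} gave non-liftable blow-ups of $\PP^d$ for $d\geq5$. Achinger and Zdanowicz \cite{az} gave rational examples whose cohomology is generated by algebraic cycles, and Hu and Zhang \cite{hz} recently found simply connected examples that are obstructed by their cohomology rings. One of the examples of \cite{az} is the threefold
$$
 \rho\,:\,X_p\,\to\,\PP^3_k
$$
obtained by blowing up all $\FF_p$-rational points, and then the strict transforms of all $\FF_p$-rational lines. This is the standard compactification of Drinfeld's half-space, see \cite{langer}. The usual way to see that such a variety does not lift is to blow down a hypothetical lift. This argument is not available for a cover $f:Y\to X_p$, because $Rf_\ast\OO_Y$ is in general much larger than $\OO_{X_p}$. Nevertheless, we prove the following.

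\begin{Theorem}
\label{thm:rational}
For every prime $p$, the rational threefold $X_p$ has no liftable cover.
\end{Theorem}

The motive of $X_p$ is a sum of Tate motives, and its fundamental group is trivial. From this one example we obtain counter-examples in every birational class.

\begin{Theorem}
\label{thm:blowups}
Let $X$ be a smooth projective variety of dimension at least $3$ over $k$. Then there is a sequence of blow-ups in smooth centers $X'\to X$ such that $X'$ has no liftable cover.
\end{Theorem}

The bound on the dimension is sharp, see Remark \ref{rem:surfaces}. Of course, a rational variety is dominated by projective space via a \emph{rational map}. The example of \cite{vddb} resists rational maps as well, and our next result achieves this for simply connected varieties.

\begin{Theorem}
\label{thm:simply connected}
For every $d\geq3$, there is a simply connected smooth projective variety $X$ of dimension $d$ over $k$ such that no smooth proper variety $Y$ with a dominant rational map $Y\dashrightarrow X$ lifts to characteristic zero.
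\end{Theorem}

To prove these results, we need a kind of structure that passes to every cover and that survives in every lift. It is provided by the following theorem, which may be of independent interest.

\begin{Theorem}
\label{thm:divisors}
Let $Y$ be a smooth proper variety over $k$, and let $\pi:Y\to Z$ be a morphism to a projective variety with $\dim\pi(Y)\geq3$. Suppose that the scheme-theoretic fiber $D$ over a closed point of $Z$ is a Cartier divisor. Let $\cY$ be a smooth proper lift of $Y$ over a complete discrete valuation ring. Then $mD$ extends to a relative effective Cartier divisor on $\cY$ for some $m\geq1$.
\end{Theorem}

The obstructions to extending $D$ lie in the local cohomology group $H^2_D(Y,\OO_Y)$. In characteristic zero, this group is zero by Grauert--Riemenschneider vanishing, which fails in characteristic $p$. We assemble the obstructions into a point of a formal group, defined as in the work of Artin and Mazur \cite{am} but with supports in $D$. We then show that this formal group is finite, using Baudin's vanishing theorem for Witt canonical sheaves \cite{baudin}. Theorem \ref{thm:divisors} is close in spirit to the Lefschetz theorems for local Picard groups of Koll\'ar \cite{kollar} and of Bhatt and de Jong \cite{bdj}. However, we do not assume that $\pi$ lifts, nor that $D$ is isolated among the special fibers of $\pi$.

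It turns out that Theorem \ref{thm:divisors} applies to the pullback of every boundary divisor of $X_p$. A liftable cover would thus produce a complex variety carrying a configuration of divisors modeled on $\PP^3(\FF_p)$. Using logarithmic $1$-forms, we turn such a configuration into an embedding of $\PP^2(\FF_p)$ into a projective plane of characteristic zero, which is absurd.

This last step uses complex Hodge theory, and so our results do not exclude covers with a non-algebraizable formal lift. We also do not know whether every simply connected surface has a liftable cover.

\begin{Organization}
Section \ref{sec:divisors} studies local cohomology along a divisorial fiber and contains the proof of Theorem \ref{thm:divisors}. In Section \ref{sec:complex}, which is independent of it, we rule out the relevant configuration of divisors over the complex numbers. The two are combined in Section \ref{sec:examples}, where we prove Theorems \ref{thm:rational}, \ref{thm:blowups}, and \ref{thm:simply connected}.
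\end{Organization}

\section*{Notation and Conventions}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties are integral and separated. A smooth proper variety $Y$ over $k$ \emph{lifts to characteristic zero} if it is the special fiber of a smooth proper scheme over a discrete valuation ring of characteristic zero with residue field $k$. We may always complete this ring. Since $k$ is arbitrary and our constructions commute with field extensions, allowing larger residue fields does not affect our results. Simply connected means that the \'etale fundamental group is trivial.

A \emph{flat} is a point, line, or plane of $\PP^3$ that is defined over $\FF_p$. The letter $H$ is reserved for flats that are planes. Two flats are \emph{comparable} if one contains the other.

\section{Divisors that are fibers}
\label{sec:divisors}

This section is devoted to Theorem \ref{thm:divisors}. We establish some finiteness properties of local cohomology in \S\ref{subsec:local}, deduce a vanishing result for Witt vectors in \S\ref{subsec:witt}, and apply it to deformations in \S\ref{subsec:lifting}. It is convenient to have a name for the divisors in question.

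\begin{Definition}
\label{def:punctual}
An effective Cartier divisor $D$ on a smooth proper variety $Y$ over $k$ is \emph{punctual} if there are a morphism $\pi:Y\to Z$ to a projective variety with $\dim\pi(Y)\geq3$ and a closed point $o\in Z$ such that $D=\pi^{-1}(o)$ as schemes.
\end{Definition}

The pullback of a punctual divisor along a surjective morphism of smooth proper varieties is punctual. Also, $\OO_Y(-D)|_D$ is globally generated, being a quotient of $\mm_o/\mm_o^2\otimes_k\OO_D$.

\subsection{Local cohomology}
\label{subsec:local}

Let $\pi:Y\to Z$ be any morphism from a smooth proper variety of dimension $d$ to a projective variety, and let $D$ be the fiber over a closed point $o$. For a vector bundle $\cE$ on $Y$, Grothendieck duality for $\pi$ and local duality at $o$ show that
\begin{equation}
\label{eq:duality}
 H^i_D(Y,\cE)\quad\mbox{is Matlis dual to}\quad \big(R^{d-i}\pi_\ast(\cE^\vee\otimes\omega_Y)\big)^\wedge_o .
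\end{equation}
The scheme $W_nY=(Y,W_n\OO_Y)$ has dualizing complex $W_n\omega_Y[d]$ and is proper over $W_nZ$. So, in the same way,
\begin{equation}
\label{eq:witt duality}
 H^i_D(Y,W_n\OO_Y)\quad\mbox{is Matlis dual to}\quad \big(R^{d-i}\pi_\ast W_n\omega_Y\big)^\wedge_o .
\end{equation}
If $D$ is a Cartier divisor, then $H^0_D(Y,\cE)=0$ and
\begin{equation}
\label{eq:polar}
 H^1_D(Y,\cE)\,=\,\varinjlim_j\, H^0\big(Y,\,\cE(jD)/\cE\big).
\end{equation}

We will use the following part of \cite[Theorem A]{baudin}.

\begin{Theorem}[Baudin]
\label{thm:baudin}
Let $\pi:Y\to Z$ be a proper birational morphism of varieties over a perfect field of characteristic $p$, with $Y$ smooth of dimension at most $3$. Then there is an $e>0$ such that $p^e\cdot R^i\pi_\ast W_n\omega_Y=0$ for all $i>0$ and all $n\geq1$.
\end{Theorem}

\begin{Proposition}
\label{prop:local}
Let $D$ be a punctual divisor on a smooth proper variety $Y$. Then
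\begin{enumerate}
 \item $H^1_D(Y,\OO_Y(mD))=0$ for all $m\geq0$,
 \item $H^1_D(Y,\cE)$ is finite-dimensional for every vector bundle $\cE$,
 \item $H^2_D(Y,\OO_Y)$ is finite-dimensional, and
 \item there is an $e>0$ such that $p^e\cdot H^2_D(Y,W_n\OO_Y)=0$ for all $n\geq1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\pi$ and $o$ be as in Definition \ref{def:punctual}, and let $d=\dim Y$. We first assume that $Y$ is projective.

Given a vector bundle $\cE$, let $A\subset Y$ be a general hypersurface section of large degree. By \eqref{eq:duality} and relative Serre vanishing, $H^i_D(Y,\cE(-A))=0$ for $i<d$. Hence,
\begin{equation}
\label{eq:restriction}
 H^i_D(Y,\cE)\,\to\,H^i_{D\cap A}(A,\cE|_A)\quad\mbox{is injective for } i<d.
\end{equation}
The variety $A$ is smooth, $D\cap A$ is a Cartier divisor and is the fiber of $\pi|_A$ over $o$, and $\dim\pi(A)=\min\{\dim\pi(Y),d-1\}$.

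To prove (1), we apply \eqref{eq:restriction} repeatedly until we reach a surface $S$, on which $\pi$ is generically finite. By the Hodge index theorem, the intersection form on the components of $D\cap S$ is negative definite. The line bundle $\cL=\OO_Y(mD)|_S$ has non-positive degree on each of them. By \eqref{eq:polar}, it suffices to show that $H^0(S,\cL(\Delta)/\cL)=0$ for every effective divisor $\Delta$ supported on $D\cap S$. If $\Delta\neq0$, then $\Delta^2<0$, and so $\Delta$ has a component $C$ with $C\cdot\Delta<0$. Then $\cL(\Delta)|_C$ has no non-zero sections, and we conclude by induction from the exact sequence
$$
 0\,\to\,\cL(\Delta-C)/\cL\,\to\,\cL(\Delta)/\cL\,\to\,\cL(\Delta)|_C\,\to\,0.
$$

Next, we reduce (2), (3), and (4) to the case $d=3$. For (2) and (3), this is immediate from \eqref{eq:restriction}. By (1), we have exact sequences
\begin{equation}
\label{eq:V}
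 0\,\to\,H^2_D(Y,W_{n}\OO_Y)\,\stackrel{V}{\longrightarrow}\,H^2_D(Y,W_{n+1}\OO_Y)\,\to\,H^2_D(Y,\OO_Y).
\end{equation}
If $d\geq4$, then $D\cap A$ is punctual on $A$, and we have the same sequences on $A$. By \eqref{eq:restriction} for $\cE=\OO_Y$ and induction on $n$, restriction to $A$ is injective on $H^2_D(Y,W_n\OO_Y)$ for all $n$. This gives the reduction for (4).

So, let $d=3$, and let $\pi':Y\to Z'$ be the first map in the Stein factorization of $\pi$. It is a birational morphism onto a normal threefold. Only finitely many of its fibers have dimension $2$, so $R^2\pi'_\ast$ of every coherent sheaf has finite length. Grauert--Riemenschneider vanishing holds for two-dimensional schemes \cite[Theorem 2.3]{lipman}. Applying it over the points of $Z'$ of codimension at most $2$, we see that $R^1\pi'_\ast\omega_Y$ has finite length, too. Since $Z'\to Z$ is finite, (2) and (3) now follow from \eqref{eq:duality}. Similarly, (4) follows from \eqref{eq:witt duality} and Theorem \ref{thm:baudin} applied to $\pi'$.

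Finally, suppose that $Y$ is only proper. By \cite{dejong}, there is an alteration $g:Y_1\to Y$ with $Y_1$ smooth and projective, and the proposition holds for $D_1=g^\ast D$. Since $Y$ is normal, a rational section of a vector bundle $\cE$ is regular as soon as its pullback to $Y_1$ is. By \eqref{eq:polar}, the map $H^1_D(Y,\cE)\to H^1_{D_1}(Y_1,g^\ast\cE)$ is therefore injective, which gives (1) and (2).

For (3), let $\mathcal C$ be the cone of $\OO_Y\to Rg_\ast\OO_{Y_1}$. It is enough to show that $H^1_D(Y,{\mathcal C})$ is finite-dimensional. With ${\mathcal Q}=g_\ast\OO_{Y_1}/\OO_Y$, we have an exact sequence
$$
 H^1_D(Y,{\mathcal Q})\,\to\,H^1_D(Y,{\mathcal C})\,\to\,H^0_D(Y,R^1g_\ast\OO_{Y_1}),
$$
whose last term is finite-dimensional because $Y$ is proper. The sheaf $\mathcal Q$ is torsion-free by normality, so it embeds into a vector bundle $\cE$ on the smooth variety $Y$. The first term then lies between $H^0_D(Y,\cE/{\mathcal Q})$ and $H^1_D(Y,\cE)$, and is finite-dimensional by (2).

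For (4), we use the trace map $Rg_\ast W_n\OO_{Y_1}\to W_n\OO_Y$ of Gros, see \cite[Chapter II]{gros} and \cite[\S2]{cr}. Its composite with $g^\ast$ is an endomorphism of $W_n\OO_Y$, which is multiplication by $\deg g$ over the dense open set where $g$ is finite, and hence everywhere. So $\deg g$ annihilates the kernel of $H^2_D(Y,W_n\OO_Y)\to H^2_{D_1}(Y_1,W_n\OO_{Y_1})$ for all $n$, and (4) follows.
\end{proof}

\subsection{A vanishing result}
\label{subsec:witt}

We now show that the torsion allowed by Proposition \ref{prop:local}(4) disappears in the limit. The argument adapts Serre's analysis of $H^1(Y,W\OO_Y)$ in \cite[\S7]{serre topology} to cohomology with supports.

\begin{Proposition}
\label{prop:witt}
Let $D$ be a punctual divisor on a smooth proper variety $Y$. Then
$$
 \varprojlim_n\, H^2_D(Y,W_n\OO_Y)\,=\,0,
$$
where the limit is taken along the restriction maps.
\end{Proposition}

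\begin{proof}
Denote this limit by $M$. It carries operators $F$ and $V$ with $VF=p$, and it is annihilated by a power of $p$. The sequences \eqref{eq:V} show that $V$ is injective on $M$. It thus suffices to prove that $F$ is injective as well.

Let $B_n\subset\Omega^1_Y$ be the image of the additive map
$$
 s_n\,:\,W_n\OO_Y\,\to\,\Omega^1_Y,\qquad (a_0,\dots,a_{n-1})\,\mapsto\,\sum_{i=0}^{n-1}a_i^{p^{n-1-i}-1}\,da_i.
$$
We recall the following facts from \cite[\S7]{serre topology} and \cite[0.2.2 and I.3.11]{illusie}. The sequence
$$
 0\,\to\,W_n\OO_Y\,\stackrel{F}{\longrightarrow}\,W_n\OO_Y\,\stackrel{s_n}{\longrightarrow}\,B_n\,\to\,0
$$
is exact, and restriction of Witt vectors induces the Cartier operator $C:B_{n+1}\to B_n$. We have $B_n\subset B_{n+1}$, and $C^n$ vanishes on $B_n$. Lastly, $\Omega^1_Y/B_n$ is locally free when viewed as an $\OO_Y$-module via the $n$-th power of Frobenius.

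By Proposition \ref{prop:local}(1) and induction, $H^1_D(Y,W_n\OO_Y)=0$. So the kernel of $F$ on $H^2_D(Y,W_n\OO_Y)$ is $H^1_D(Y,B_n)$, and
$$
 \ker(F:M\to M)\,=\,\varprojlim_{C}\, H^1_D(Y,B_n).
$$
Since $H^0_D(Y,\Omega^1_Y/B_n)=0$, the groups $H^1_D(Y,B_n)$ form an increasing sequence of subspaces of $H^1_D(Y,\Omega^1_Y)$. By Proposition \ref{prop:local}(2), this sequence is constant from some index $N$ on. Thus, for every $n$, each element of $H^1_D(Y,B_{n+N})$ comes from $H^1_D(Y,B_N)$ and is annihilated by $C^N$. It follows that the inverse limit is zero.
\end{proof}

\subsection{Lifting punctual divisors}
\label{subsec:lifting}

We are now ready to prove the lifting theorem.

\begin{proof}[Proof of Theorem \ref{thm:divisors}]
Let $(R,\mm)$ be the base ring of $\cY$. For an Artinian local $R$-algebra $A$ with residue field $k$, we regard $\OO_{\cY_A}$ as a sheaf on the topological space $Y$, and we set
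$$
 \cU_A\,=\,\ker\big(\OO_{\cY_A}^\times\to\OO_Y^\times\big)\qquad\mbox{and}\qquad \Phi(A)\,=\,H^2_D(Y,\cU_A).
$$
By flatness, $\cU_A$ is an iterated extension of copies of $\OO_Y$. Hence, $H^1_D(Y,\cU_A)=0$ by Proposition \ref{prop:local}(1).

We first show that $\Phi$ is pro-representable. If $A'\to A$ is surjective and $A''\to A$ is arbitrary, flatness gives an exact sequence
$$
 1\,\to\,\cU_{A'\times_AA''}\,\to\,\cU_{A'}\times\cU_{A''}\,\to\,\cU_A\,\to\,1.
$$
Since $H^1_D(Y,\cU_A)=0$, we obtain $\Phi(A'\times_AA'')=\Phi(A')\times_{\Phi(A)}\Phi(A'')$. The tangent space of $\Phi$ is $H^2_D(Y,\OO_Y)$, which is finite-dimensional by Proposition \ref{prop:local}(3). By Schlessinger's criterion \cite[Theorem 2.11]{schlessinger}, $\Phi$ is pro-represented by a complete Noetherian local $R$-algebra $\Lambda$.

We claim that $\Lambda$ is finite over $R$. Consider $A_j=k[t]/(t^{j+1})$ as an $R$-algebra via $R\to k$. Then $\cU_{A_j}$ is the sheaf of big Witt vectors of length $j$ of $\OO_Y$. The Artin--Hasse exponential gives isomorphisms
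$$
 \cU_{A_j}\,\cong\,\prod_{i\leq j,\ p\nmid i}W_{n(i,j)}\OO_Y,\qquad n(i,j)\,=\,\#\{s\geq0\,:\,ip^s\leq j\},
$$
which are compatible with truncation in $j$. Proposition \ref{prop:witt} therefore shows that $\varprojlim_j\Phi(A_j)=0$. In other words, the only local $k$-algebra homomorphism $\Lambda/\mm\Lambda\to k[[t]]$ is the one that factors through $k$. If $\Lambda/\mm\Lambda$ had positive dimension, then normalizing a one-dimensional integral quotient would yield a second one. So $\Lambda/\mm\Lambda$ is Artinian, and the claim follows by completeness. In particular,
$$
 G\,=\,\varprojlim_j\,\Phi(R/\mm^j)\,=\,\Hom_{R\text{-alg}}(\Lambda,R)
$$
is a finite group. Let $m$ be its order.

Put $Y_j=\cY\otimes_RR/\mm^j$. The group $H^1_D(Y,\OO_{Y_j}^\times)$ classifies line bundles on $Y_j$ together with a trivialization away from $D$. It fits into an exact sequence
$$
 0\,\to\,H^1_D(Y,\OO_{Y_j}^\times)\,\to\,H^1_D(Y,\OO_Y^\times)\,\stackrel{\partial_j}{\longrightarrow}\,\Phi(R/\mm^j).
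$$
Let $c\in H^1_D(Y,\OO_Y^\times)$ be the class of $\OO_Y(D)$ with its canonical section. The classes $\partial_j(c)$ define an element of $G$, and so $\partial_j(mc)=0$ for all $j$. Thus, $mc$ lifts uniquely to each $Y_j$. We obtain a compatible system of line bundles $\cL_j$ lifting $\OO_Y(mD)$, with compatible sections $s_j$ over the complement of $D$.

Since $\cL_j$ is an iterated extension of copies of $\OO_Y(mD)$, Proposition \ref{prop:local}(1) gives $H^0_D(Y,\cL_j)=H^1_D(Y,\cL_j)=0$. Hence, each $s_j$ extends uniquely to a global section of $\cL_j$. By Grothendieck's existence theorem, the system $(\cL_j,s_j)$ comes from a line bundle with a section on $\cY$. On the special fiber, this section cuts out the Cartier divisor $mD$. Its zero scheme is therefore a relative effective Cartier divisor extending $mD$.
\end{proof}

\begin{Remark}
The assumption $\dim\pi(Y)\geq3$ cannot be dropped. If $\pi$ contracts a $(-2)$-curve $D$ on a K3 surface, then $D$ is a scheme-theoretic fiber, but there are lifts on which no multiple of $D$ extends.
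\end{Remark}

\section{Configurations of divisors in characteristic zero}
\label{sec:complex}

In this section, we work over $\CC$. In \S\ref{subsec:forms}, we attach logarithmic $1$-forms to homologically trivial divisors and determine when two of them are proportional. In \S\ref{subsec:configuration}, we use this to exclude configurations modeled on $\PP^3(\FF_p)$.

\subsection{Logarithmic forms}
\label{subsec:forms}

The forms below were used by Pereira \cite{pereira} in his approach to Totaro's theorem \cite{totaro}, according to which three disjoint divisors with proportional classes define a fibration; see also \cite{bps}.

Let $M$ be a smooth projective complex variety, let $\Gamma\subset M$ be a simple normal crossing divisor, and let $U=M\setminus\Gamma$. Let $N$ be the space of $\RR$-divisors that are supported on $\Gamma$ and have trivial class in $H^2(M,\RR)$. We write $\Delta_C$ for the coefficient of a component $C$ of $\Gamma$ in $\Delta\in N$. Recall from \cite[\S3.2]{deligne} that global logarithmic forms are closed, and that $H^0(M,\Omega^q_M(\log\Gamma))$ injects into $H^q(U,\CC)$, with image $F^qH^q(U,\CC)$.

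\begin{Lemma}
\label{lem:forms}
For every $\Delta\in N$, there is a unique $\omega_\Delta\in H^0(M,\Omega^1_M(\log\Gamma))$ that has purely imaginary periods on $U$ and residue $\Delta_C$ along each component $C$. It depends $\RR$-linearly on $\Delta$. Moreover, $\omega_\Delta\wedge\omega_{\Delta'}=0$ if and only if
\begin{equation}
\label{eq:determinant}
 \Delta_C\,\Delta'_{C'}\,-\,\Delta_{C'}\,\Delta'_C\,=\,0
\end{equation}
for all components $C,C'$ of $\Gamma$ that meet.
\end{Lemma}

\begin{proof}
Up to a constant, the boundary map of the residue sequence
$$
 0\,\to\,\Omega^1_M\,\to\,\Omega^1_M(\log\Gamma)\,\to\,\bigoplus_C\OO_C\,\to\,0
$$
sends $\Delta$ to its class in $H^1(M,\Omega^1_M)$, which is zero. So there is a form $\omega$ with the required residues. Its periods along small loops around the components of $\Gamma$ are purely imaginary, and hence the real part of its class in $H^1(U,\CC)$ comes from $H^1(M,\RR)$. Every class in $H^1(M,\RR)$ is the real part of a unique holomorphic $1$-form. Subtracting this form from $\omega$, we obtain existence and uniqueness. Linearity follows from uniqueness.

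Let $\eta=\omega_\Delta\wedge\omega_{\Delta'}$. Up to sign, the left hand side of \eqref{eq:determinant} is the double residue of $\eta$ along $C\cap C'$, and so it vanishes if $\eta=0$. Conversely, suppose that all double residues vanish. Then $\eta$ is a section of $W_1\Omega^2_M(\log\Gamma)$, so its class $[\eta]$ lies in the part $W_3$ of the weight filtration on $H^2(U,\CC)$. This class also lies in $F^2$, and it is real, being a product of two purely imaginary classes. In a mixed Hodge structure, $F^2\cap\overline{F^2}\cap W_3=0$. Thus $[\eta]=0$, and therefore $\eta=0$.
\end{proof}

\subsection{A configuration that does not exist}
\label{subsec:configuration}

We need a classical fact, which goes back to von Staudt. We include its proof in the form that we will use.

\begin{Lemma}
\label{lem:staudt}
Let $E$ be a vector space over a field $K$ of characteristic zero, and let $\iota:\PP^2(\FF_p)\to E$ be an injective map that sends every line into an affine line. Then the image of $\iota$ is contained in an affine line.
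\end{Lemma}

\begin{proof}
Suppose not. Since $\iota$ is injective, the preimage of an affine subspace contains the line through any two of its points. So if this preimage contains three non-collinear points, it is all of $\PP^2(\FF_p)$. It follows that $\iota$ preserves non-collinearity, and that its image spans an affine plane. We complete this plane to $\PP^2(K)$. Then $\iota$ is compatible with joining two distinct points and with intersecting two distinct lines.

Choose coordinates on $\PP^2(K)$ such that $\iota$ preserves the coordinates of
$$
 e_1=(1:0:0),\quad e_2=(0:1:0),\quad a_0=(0:0:1),\quad u=(1:1:1).
$$
Over any field, we can define
$$
 w\,=\,\overline{e_1e_2}\cap\overline{a_0u},\qquad b_n\,=\,\overline{a_nw}\cap\overline{e_1u},\qquad a_{n+1}\,=\,\overline{b_ne_2}\cap\overline{e_1a_0},
$$
and we find $w=(1:1:0)$, $b_n=(n+1:1:1)$, and $a_n=(n:0:1)$. Hence, $\iota$ maps $(n:0:1)$ to $(n:0:1)$ for all $n\geq0$. Comparing $n=0$ and $n=p$ gives a contradiction.
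\end{proof}

Given divisors $\Gamma_L$ indexed by the flats $L$, and two distinct planes $H$ and $H'$, we put
\begin{equation}
\label{eq:pencil}
 \Gamma(H,H')\,=\,\sum_{L\subseteq H,\ L\not\subseteq H'}\Gamma_L.
\end{equation}
No flat occurring in $\Gamma(H,H')$ is comparable to a flat occurring in $\Gamma(H',H)$. The proof of the next result linearizes the configuration by passing to differentials, as Ingleton \cite{ingleton} did for algebraic matroids in characteristic zero.

\begin{Proposition}
\label{prop:configuration}
Let $M$ be a smooth proper complex variety. There is no family of non-zero effective divisors $\Gamma_L$ on $M$, indexed by the flats, such that
\begin{enumerate}
 \item $\Gamma_L\cap\Gamma_{L'}=\emptyset$ whenever $L$ and $L'$ are not comparable,
 \item the class of $\sum_{L\subseteq H}\Gamma_L$ in $H^2(M,\QQ)$ is independent of the plane $H$, and
 \item $[\Gamma(H_1,H_2)]\cdot[\Gamma(H_3,H_4)]\neq0$ in $H^4(M,\QQ)$ for some planes $H_1\neq H_2$ and $H_3\neq H_4$.
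\end{enumerate}
\end{Proposition}

\begin{proof}
Suppose that such a family exists. The conditions are preserved by pullback along birational morphisms. By Chow's lemma and resolution of singularities, we may thus assume that $M$ is projective and that the union $\Gamma$ of the $\Gamma_L$ is a simple normal crossing divisor.

Fix a plane $H_0$. By (2), the divisor $\sum_{L\subseteq H}\Gamma_L-\sum_{L\subseteq H_0}\Gamma_L$ lies in $N$ for every plane $H$. Let $\omega_H$ be the form attached to it by Lemma \ref{lem:forms}. We view the $\omega_H$ as points of the vector space $E$ of rational $1$-forms over the function field $K=\CC(M)$. The difference $\omega_H-\omega_{H'}$ is the form attached to
$$
 \Gamma(H,H')\,-\,\Gamma(H',H).
$$
The two terms are non-zero, and they are disjoint by (1). In particular, the points $\omega_H$ are pairwise distinct.

We first show that three distinct planes $H,H',H''$ through a common line $\ell$ give collinear points. The divisors $\Gamma(H,H')$ and $\Gamma(H,H'')$ are equal, since both are the sum of the $\Gamma_L$ with $L\subseteq H$ and $L\not\subseteq\ell$. Call this divisor $\Theta$, and define $\Theta'$ and $\Theta''$ likewise. These three divisors are pairwise disjoint. Let $\Delta=\Theta-\Theta''$ and $\Delta'=\Theta'-\Theta''$. For a component $C$ of $\Gamma$, the vector $(\Delta_C,\Delta'_C)$ is a multiple of $(1,0)$, $(0,1)$, or $(1,1)$ if $C$ lies in $\Theta$, $\Theta'$, or $\Theta''$, respectively, and it is zero otherwise. So the vectors of two components that meet are linearly dependent. By Lemma \ref{lem:forms},
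$$
 (\omega_H-\omega_{H''})\wedge(\omega_{H'}-\omega_{H''})\,=\,0,
$$
which means that the three points lie on an affine line of $E$.

Next, we show that the $\omega_H$ do not all lie on one affine line. With the planes from (3), let
$$
 \Delta\,=\,\Gamma(H_1,H_2)-\Gamma(H_2,H_1)\qquad\mbox{and}\qquad\Delta'\,=\,\Gamma(H_3,H_4)-\Gamma(H_4,H_3).
$$
There is a component $C'$ of $\Gamma(H_3,H_4)$ with $[\Gamma(H_1,H_2)]\cdot[C']\neq0$. As $\Gamma(H_1,H_2)$ and $\Gamma(H_2,H_1)$ have the same class, $C'$ meets both of them. As they are disjoint, it is contained in neither. Hence, $\Delta_{C'}=0$ and $\Delta'_{C'}>0$. If $C$ is a component of $\Gamma(H_1,H_2)$ that meets $C'$, then $\Delta_C>0$, and \eqref{eq:determinant} fails. Thus, $\omega_{H_1}-\omega_{H_2}$ and $\omega_{H_3}-\omega_{H_4}$ are linearly independent over $K$.

We can therefore choose three planes whose points in $E$ are not collinear. They have an $\FF_p$-rational point $P$ in common. The planes through $P$ are the points of a projective plane isomorphic to $\PP^2(\FF_p)$, whose lines are the pencils of planes containing a rational line through $P$. On it, the map $H\mapsto\omega_H$ contradicts Lemma \ref{lem:staudt}.
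\end{proof}

\section{Counter-examples}
\label{sec:examples}

We now answer Question \ref{question}. We treat the threefold $X_p$ in \S\ref{subsec:threefold}. The examples in \S\ref{subsec:blowups} and \S\ref{subsec:simply connected} are then obtained by constructing surjections onto it.

\subsection{A rational threefold}
\label{subsec:threefold}

Every flat $L$ determines a prime divisor $D_L$ on $X_p$: the exceptional prime divisor with image $L$ if $L$ is a point or a line, and the strict transform of $L$ if it is a plane. We define $D(H,H')$ as in \eqref{eq:pencil}, and we choose a linear form $\lambda_H$ defining each plane $H$.

\begin{Lemma}
\label{lem:boundary}
The divisors $D_L$ have the following properties.
\begin{enumerate}
 \item If $L$ and $L'$ are not comparable, then $D_L\cap D_{L'}=\emptyset$.
 \item For every plane $H$, we have $\rho^\ast H=\sum_{L\subseteq H}D_L$.
 \item For $H\neq H'$, the function $\lambda_H/\lambda_{H'}$ defines a morphism $X_p\to\PP^1$, whose fiber over $0$ is $D(H,H')$.
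 \item Every $D_L$ is punctual.
\end{enumerate}
\end{Lemma}

\begin{proof}
If two incomparable flats meet, their intersection is a flat. If it is a point, they have no common tangent direction there, and so they are separated by the first blow-up. Otherwise, they are planes. After the first blow-up, these meet transversally along the strict transform of a line, and so they are separated by the second blow-up. This proves (1). Assertion (2) holds because a plane has multiplicity one along each flat that it contains. By (2), the divisor of $\lambda_H/\lambda_{H'}$ is $D(H,H')-D(H',H)$. Its two terms are disjoint by (1), which gives (3).

To prove (4), let $I$ be the set of pairs of planes $(H,H')$ with $L\subseteq H$ and $L\not\subseteq H'$. By (3), we have a morphism
$$
 \pi_L\,=\,(\lambda_H/\lambda_{H'})_{(H,H')\in I}\,:\,X_p\,\to\,(\PP^1)^I.
$$
The forms $\lambda_{H'}$ with $L\not\subseteq H'$ span the space of all linear forms, so $\pi_L$ is birational onto its image. Its fiber over $(0,\dots,0)$ is the scheme-theoretic intersection of the divisors $D(H,H')$ with $(H,H')\in I$, all of which contain $D_L$. It remains to find, for a given point $x\in X_p$, a pair in $I$ such that $D(H,H')=D_L$ near $x$.

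By (1), the flats $L'$ with $x\in D_{L'}$ form a chain. Extend it to a full flag
$$
 \emptyset=L_{-1}\,\subset\,L_0\,\subset\,L_1\,\subset\,L_2\,\subset\,L_3=\PP^3
$$
defined over $\FF_p$. Let $i$ be maximal with $L_i\subseteq L$, and let $j$ be minimal with $L\subseteq L_j$. Choose a plane $H$ that contains $L$ but not $L_{i+1}$, and a plane $H'$ that contains $L_{j-1}$ but not $L$. If $D_{L_r}$ occurs in $D(H,H')$, then $j\leq r\leq i$, and so $L\subseteq L_r\subseteq L$. Hence, no component of $D(H,H')$ other than $D_L$ passes through $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let $f:Y\to X_p$ be a surjective morphism from a smooth proper variety. Suppose that $Y$ has a smooth proper lift $\cY$ over a complete discrete valuation ring $R$ whose fraction field $K$ has characteristic zero.

By Lemma \ref{lem:boundary}(4), the divisors $f^\ast D_L$ are punctual. By Theorem \ref{thm:divisors}, there are an integer $m\geq1$ and relative effective Cartier divisors ${\mathcal D}_L\subset\cY$ with special fibers $m f^\ast D_L$. Here we may use the same $m$ for all of the finitely many flats. Let $\Gamma_L$ be the geometric generic fiber of ${\mathcal D}_L$. By flatness, it is a non-zero effective divisor on $\cY_{\overline K}$. We check the three conditions of Proposition \ref{prop:configuration}.

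If $L$ and $L'$ are not comparable, then ${\mathcal D}_L\cap{\mathcal D}_{L'}$ is proper over $R$ and has empty special fiber. So it is empty, which is condition (1). For the other two conditions, we fix a prime $\ell\neq p$. Smooth and proper base change gives a ring isomorphism
$$
 H^\ast_{\text{\'et}}(\cY_{\overline K},\QQ_\ell)\,\cong\,H^\ast_{\text{\'et}}(Y,\QQ_\ell)
$$
that sends $[\Gamma_L]$ to $mf^\ast[D_L]$. Thus, condition (2) holds in $\ell$-adic cohomology by Lemma \ref{lem:boundary}(2). Next, let $H_0,H_1,H_2$ be three coordinate planes. The morphism
$$
 (\lambda_{H_1}/\lambda_{H_0},\,\lambda_{H_2}/\lambda_{H_0})\circ f\,:\,Y\,\to\,\PP^1\times\PP^1
$$
is surjective, and so it induces an injection on cohomology. By Lemma \ref{lem:boundary}(3), it pulls back the class of a point to $f^\ast[D(H_1,H_0)]\cdot f^\ast[D(H_2,H_0)]$. This product is therefore non-zero, and condition (3) holds in $\ell$-adic cohomology, too.

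Finally, $\cY_{\overline K}$ and the $\Gamma_L$ are defined over the algebraic closure of a finitely generated field, which we embed into $\CC$. By the comparison with singular cohomology, we obtain a family of divisors that contradicts Proposition \ref{prop:configuration}.
\end{proof}

\subsection{Arbitrary birational classes}
\label{subsec:blowups}

By Theorem \ref{thm:rational}, a variety that maps onto $X_p$ has no liftable cover. We now produce such varieties by blowing up.

\begin{proof}[Proof of Theorem \ref{thm:blowups}]
Let $s_0,\dots,s_3$ be general sections of a very ample line bundle on $X$. For a subspace $V\subseteq\FF_p^4$, let $X_V$ be the common zero scheme of the sections $\sum a_is_i$ with $(a_i)\in V$. There are only finitely many such $V$, so by Bertini's theorem each $X_V$ is empty or smooth of codimension $\dim V$.

Let $X_1\to X$ be the blow-up of the base locus $X_{\FF_p^4}$, and let $q:X_1\to\PP^3$ be the morphism defined by the $s_i$. Along the base locus, the $s_i$ are part of a system of local coordinates, and so $q$ is smooth along the exceptional divisor. It follows that the preimage under $q$ of every flat $L$ is smooth, of the same codimension as $L$. In particular, $q$ is smooth along its fibers over the rational points. These fibers are non-empty because $\dim X\geq3$, and hence $q$ is surjective.

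Let $X_2\to X_1$ be the blow-up of these fibers. Then $X_2$ is the base change of $X_1$ to the blow-up of $\PP^3$ in its rational points. The preimages in $X_2$ of the strict transforms of the rational lines are therefore smooth and pairwise disjoint. Blowing them up, we obtain a smooth projective variety $X'$ with a surjective morphism to $X_p$.
\end{proof}

\begin{Remark}
\label{rem:surfaces}
Theorem \ref{thm:blowups} fails for surfaces. Blowing up a closed point preserves liftability, see \cite[Proposition 2.2]{ls}. Thus, if a smooth projective surface $X$ is the image of a liftable smooth projective surface $Y$, then so is every smooth projective surface $X'$ birational to $X$: we only have to resolve the indeterminacies of $Y\dashrightarrow X'$.
\end{Remark}

\subsection{Rational maps}
\label{subsec:simply connected}

A rational map from a smooth variety to a proper variety without rational curves is a morphism, see \cite[Corollary 1.44]{debarre}. So, for Theorem \ref{thm:simply connected}, we look for a simply connected variety that maps onto $X_p$ and contains no rational curves. We use the following special case of the Ampleness Theorem of \cite{xie}, which holds over every infinite field.

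\begin{Theorem}[Xie]
\label{thm:xie}
The intersection of $d$ general hypersurfaces of sufficiently large degree in $\PP^{2d}_k$ has ample cotangent bundle.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:simply connected}]
Let $Z$ be a smooth $d$-dimensional complete intersection as in Theorem \ref{thm:xie}. It contains no rational curve, since the normalization $\nu:\PP^1\to Z$ of such a curve would give a non-zero map from the ample bundle $\nu^\ast\Omega^1_Z$ to $\OO_{\PP^1}(-2)$.

Fix a projective embedding of $X_p\times Z$, and let $X$ be its intersection with three general hypersurfaces of degree $n\geq d$. Then $X$ is a smooth projective variety of dimension $d$. The smooth rational variety $X_p$ is simply connected \cite[XI.1.2]{sga1}. By the Lefschetz theorem \cite[XII.3.5]{sga2} and the K\"unneth formula \cite[X.1.7]{sga1}, so are $Z$, $X_p\times Z$, and $X$. As $d\geq3$, the three hypersurfaces have a common point on every fiber $\{x\}\times Z$, and so $X\to X_p$ is surjective.

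We claim that $X\to Z$ is finite. Suppose that $T\subseteq X_p\times Z$ is a closed subset whose fibers over $Z$ have dimension at most $r$, where $r\geq1$. Containing a given variety of positive dimension imposes at least $n+1$ linear conditions on a hypersurface of degree $n$. Since $n+1>\dim Z$, a general hypersurface contains no $r$-dimensional component of any fiber of $T\to Z$. Applying this three times, starting with $T=X_p\times Z$, proves the claim. In particular, $X$ contains no rational curves.

Now, let $Y\dashrightarrow X$ be a dominant rational map from a smooth proper variety. It is then a surjective morphism, and so $Y$ maps onto $X_p$. By Theorem \ref{thm:rational}, $Y$ does not lift to characteristic zero.
\end{proof}

\end{document}
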